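\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{defs}{Definition}[section]
\newtheorem{them}[defs]{THEOREM}
\newtheorem{lemma}[defs]{Lemma}
\newtheorem{props}[defs]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ha}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\JJ}{\mathcal J}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\renewcommand{\SS}{\mathcal S}
\newcommand{\da}{\,d\alpha}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Solitary gravity-capillary waves with infinite depth\\ exist at almost every subcritical speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
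\maketitle

\begin{abstract}
We give an existence theory, free of smallness assumptions, for solitary waves on a two-dimensional perfect fluid of infinite depth in irrotational flow under gravity and surface tension. Linear waves travel no slower than $c_{\min}=(4g\sigma)^{1/4}$, and solitary waves have so far been constructed only for speeds slightly below this value. We prove that they exist for almost every speed $c\in(0,c_{\min})$. The waves are smooth, have finite energy and are described by a conformal immersion of a half-plane, so that their profiles may overhang or intersect themselves. They are obtained by a mountain-pass argument for the action in its natural energy space, in which compactness can be lost through the formation of droplets. We exclude this possibility by showing that a droplet attached at a single point never offers the cheapest route over the pass.
\end{abstract}

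\section{Introduction}

\subsection{The model}

We study a two-dimensional perfect fluid of unit density and infinite depth, in irrotational flow under the action of gravity and surface tension. This is what remains of the two-layer model of Breit \& Wahl\'en \cite{BW} when the density of the upper layer is set to zero. In a frame moving with a wave of speed $c>0$ the flow is steady. Its stream function $\Psi$ is harmonic, $\nabla\Psi\to(0,c)$ at infinity, and on the free surface
\begin{equation}\label{physical}
\Psi=0,\qquad \tfrac12|\nabla\Psi|^2+gy-\sigma\varkappa=\tfrac12c^2 .
\end{equation}
Here $g>0$ is the acceleration due to gravity, $\sigma>0$ is the coefficient of surface tension and $\varkappa$ is the curvature of the surface. Measuring lengths in units of $(\sigma/g)^{1/2}$ and speeds in units of $(g\sigma)^{1/4}$, we may take $g=\sigma=1$.

Large waves are not expected to be graphs. We therefore parametrise the fluid by a holomorphic map
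\[
z(w)=w+Z(w),\qquad w=\alpha+i\beta\in\HH:=\{\beta<0\},
\]
and set $\Psi=c\beta$. Throughout the paper we write
\[
a=\tfrac12c^2,\qquad Z=\xi+iy,\qquad W=Z',\qquad z'=|z'|e^{i\theta},\qquad t=e^{i\theta}.
\]
The surface is the curve $z(\R)$, its height is $y(\alpha)$ and its curvature is $\theta_\alpha/|z'|$. Hence \eqref{physical} becomes
\begin{equation}\label{Bernoulli}
\frac{a}{|z'|^2}+y-\frac{\theta_\alpha}{|z'|}=a\qquad\text{on }\R .
\end{equation}
We denote the Hardy spaces of $\HH$ by $\Ha^p$ and identify their elements with their boundary values.

\begin{defs}\label{def wave}
A \emph{solitary wave} with speed $c$ is a function $Z\ne0$ such that $Z,Z'\in\Ha^2$, all derivatives of $Z$ are bounded and continuous on $\overline\HH$, $z'\neq0$ on $\overline\HH$, and \eqref{Bernoulli} holds.
\end{defs}

Such a wave is localised, has finite energy and has no singularities in the fluid or on the surface. If the curve $z(\R)$ is simple, then $z$ is univalent and the flow takes place in a planar domain. Otherwise the fluid overlaps itself, as it does in the steepest of Crapper's exact capillary waves.

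\subsection{Heuristics}

Linear waves with wavenumber $k$ satisfy $c^2=|k|+|k|^{-1}$, so their least speed is $c_{\min}=\sqrt2$. We call $c$ \emph{subcritical} if $c<c_{\min}$, and assume from now on that this is the case, that is, $0<a<1$.

Equation \eqref{Bernoulli} is associated with the action
\begin{equation}\label{action}
\JJ=\SS+\NN,\qquad \NN=\VV-2a\TT,
\end{equation}
in which
\[
\SS(Z)=\int_\R\big(|1+W|-1-\re W\big)\da,\quad
\VV(Z)=\frac12\int_\R y^2(1+\re W)\da,\quad
\TT(Z)=\frac12\int_\R y\re W\da .
\]
The quantities $\SS$, $\VV$ and $2a\TT$ are the surface, gravitational and kinetic energies. The quadratic part of $\JJ$ is $\frac12\int(k^2-2a|k|+1)|\hat y|^2\,dk$. It is positive definite precisely for subcritical speeds, which suggests looking for a mountain pass.

The difficulty is that length and area are conformally invariant. A piece of fluid of fixed size can therefore be parametrised by an arbitrarily small part of $\HH$, and in the limit it becomes a droplet attached to the rest of the fluid at one point. Let $\mathfrak K$ be the class of compact convex sets $K$ with non-empty interior such that $0\in K\subset\{\im\zeta\le0\}$. Hanging the droplet $rK$ from a point of the surface at depth $d\geq0$ changes the action by
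\begin{equation}\label{Phi K}
\Phi_{K,d}(r)=r|\partial K|-r^2(a+d)|K|-r^3\int_K|\im\zeta|\,dA ,
\end{equation}
where $|\partial K|$ and $|K|$ denote perimeter and area. This function rises and then falls to $-\infty$, so growing a droplet is one way over the pass. If it were the cheapest way, the weak limit of a Palais--Smale sequence would carry the weight of the droplet as a point force and would not be a wave.

One cannot expect a crude estimate to settle the matter. For $a=0$ the static equation $\varkappa=y$ is solved by Euler's looped elastica, which is exactly a V-shaped trough with a droplet hanging from its vertex. The way out is that such a curve bounds more than one Riemann surface. Where the droplet overlaps the main body of fluid, the two can be slit and glued crosswise. This leaves the curve, and hence $\SS$ and $\VV$, unchanged, while by subordination it strictly increases $\TT$.

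\subsection{Main results}

Our main result, Theorem \ref{main}, is that \emph{a solitary wave exists for almost every subcritical speed}. No restriction is placed on the amplitude or the slope. The proof has three steps.
\begin{itemize}
\item[1.] We work in the space of all holomorphic $Z$ of finite energy, allowing $z'$ to vanish. In this linear space $\SS$ is convex and $\NN$ is a cubic polynomial. Every non-zero critical point nevertheless turns out to be smooth and free of branch points (Theorem \ref{regularity}).
\item[2.] For almost every $a$ we find a bounded Palais--Smale sequence which lies next to the valley $\CC$ around the rest state, that is, the component containing $0$ of the set where $\JJ$ is below the mountain-pass level (Theorem \ref{PS}).
\item[3.] We show that this sequence forms no droplets (Theorem \ref{compact}). If it did, we could deflate them without leaving $\CC$, and then escape from $\CC$ by growing a better droplet at the lowest point of the surface. The escape route is constructed in the appendix.
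\end{itemize}

Solitary gravity-capillary waves on deep water were computed by Longuet-Higgins \cite{LH} (see also Vanden-Broeck \& Dias \cite{VD}). He found a family of waves of depression which steepen and overhang as the speed decreases, until the surface touches itself at $c\approx0.93$. This is the reason for admitting self-intersections in Definition \ref{def wave}. Existence for $c$ close to $c_{\min}$ was proved by Iooss \& Kirrmann \cite{IK} using normal forms, and by Buffoni \cite{Bu} and Groves \& Wahl\'en \cite{GW} by minimisation in a small ball of a Sobolev space. The latter method was carried over to two layers in \cite{BW}, and Rowan \& Wan \cite{RW} constructed small waves with constant vorticity. Ifrim \& Tataru \cite{IT} showed that there are no solitary waves if either gravity or surface tension is absent. Large \emph{periodic} waves can be obtained by perturbing Crapper's solutions (Akers, Ambrose \& Wright \cite{AAW}). To our knowledge, no existence theorem for the present problem has been available away from $c_{\min}$.

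Several of our tools are borrowed. The conformal variational principle goes back to Babenko \cite{Ba}, and Buffoni, S\'er\'e \& Toland \cite{BST} applied mountain-pass methods to it for periodic gravity waves. Step 1 is in the spirit of the Riemann--Hilbert theory of Shargorodsky \& Toland \cite{ST} and of Peller and Khrushchev's results on Hankel operators with unimodular symbols (see \cite{Pe}). Step 2 combines Struwe's monotonicity trick \cite{St} with the localisation argument of Ghoussoub \& Preiss \cite{GP}. The detection of droplets follows Lions \cite{Li}, and they resemble the bubbles of Brezis \& Coron \cite{BC}. Studying the connectivity of sublevel sets near a mountain pass is an idea due to Hofer \cite{Ho}. What is new here is the exclusion of droplets in Step 3.

Let us also say what is not proved. We do not know whether the exceptional set of speeds is empty. We do not determine the speeds for which our waves are free of self-intersections, nor whether the waves form a continuous branch or are stable. The case of an upper layer of positive density is not treated.

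\section{The functional-analytic setting}

\subsection{The energy space}

Let $P$ be the orthogonal projection of $L^2(\R)$ onto $\Ha^2$ (the non-positive frequencies) and $\bar P=I-P$. We use the basic theory of Hardy spaces (Duren \cite{Du}), in particular the theorems of F.~and M.~Riesz. We also use Newman's theorem \cite{Ne}: \emph{if $f_n,f\in\Ha^1$, $f_n\to f$ locally uniformly in $\HH$ and $\|f_n\|_1\to\|f\|_1$, then $\|f_n-f\|_1\to0$.} The symbol $\|\cdot\|_p$ denotes the norm of $L^p(\R)$, and $\|\cdot\|_*$ that of $L^1(\R)+L^2(\R)$.

\begin{defs}
Let $\XX$ be the Banach space of all $Z\in\Ha^2$ which are locally absolutely continuous on $\R$ and for which $\|Z\|:=\|Z\|_2+\|Z'\|_*$ is finite.
\end{defs}

From $\|Z\|_\infty^2\le2\int|Z||W|\da$ we obtain
\begin{equation}\label{sup}
\|Z\|_\infty\le C\big(\|W\|_*+\|Z\|_2^{1/2}\|W\|_*^{1/2}\big).
\end{equation}
Each $Z\in\XX$ is continuous on $\overline\HH$ and vanishes at infinity. Moreover $(w-i)^{-2}z'\in\Ha^1$, so that $z'\ne0$ almost everywhere on $\R$. The Poisson averages $Z^s:=Z(\cdot-is)$ converge to $Z$ in $\XX$ as $s\downarrow0$. Applying Green's formula to $Z^s$ and passing to the limit gives
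\begin{equation}\label{area forms}
\int_\R y\re W\da=\iint_\HH|Z'|^2,\qquad \frac12\int_\R y^2\re W\da=\iint_\HH y|Z'|^2 .
\end{equation}
In particular $\TT\ge0$. Note also that $\|\xi\|_2=\|y\|_2$.

\subsection{Variational functionals}

The integrand $j(W)=|1+W|-1-\re W$ of $\SS$ is convex and non-negative, with $j(0)=0$ and $|\nabla j(W)|\le C\min(1,|W|)$. Hence $\SS$ is convex and Lipschitz on bounded subsets of $\XX$, and $\SS(Z^s)\le\SS(Z)$ by Jensen's inequality. The functional
\[
\NN(Z)=\int_\R\Big\{\tfrac12y^2+\big(\tfrac12y^2-ay\big)\re W\Big\}\da
\]
is a continuous polynomial on $\XX$. Since $z'\ne0$ almost everywhere, $\JJ$ is G\^ateaux differentiable with
\begin{equation}\label{derivative}
\JJ'(Z)[Y]=\re\int_\R(\bar t-1)Y'\da+\im\int_\R bY\da,\qquad b:=y+(y-a)\overline W .
\end{equation}
Here $t-1\in L^2\cap L^\infty$ and $b\in L^1+L^2$. The right-hand side of \eqref{derivative} is a bounded linear form in $Y$ for the norm $\|Y\|_2+\|Y'\|_*$, also when $Y$ is not holomorphic. Dominated convergence on compact sets, together with the smallness of the tails of $Y$, shows that
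\begin{equation}\label{weak continuity}
\JJ'(Z_n)[Y]\to\JJ'(Z)[Y]
\end{equation}
whenever $\{Z_n\}$ is bounded in $\XX$, $Z_n\to Z$ locally uniformly and $W_n\to W$ in $L^1_{\rm loc}(\R)$.

\begin{lemma}\label{coercive}
\begin{itemize}
\item[(i)] The estimate $\|W\|_*\le C(\SS(Z)+\SS(Z)^{1/2})$ holds for each $Z\in\XX$.
\item[(ii)] A set on which $\SS$ and $\JJ$ are bounded above is bounded in $\XX$.
\item[(iii)] There is a ball about $0$ on which $\JJ\ge0$ and on whose boundary $\inf\JJ>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\varrho=|1+W|$ and $U=\log\varrho-\re W$, so that $U\le j(W)$. Since $|W|^2=(\varrho-1)^2+2j(W)$, we have
\[
\min(|W|,|W|^2)\le C\big(j(W)+\varrho-1-\log\varrho\big)=C\big(2j(W)-U\big).
\]
It therefore suffices to show that $\int U\da\ge0$. The function $U$ is majorised in $\HH$ by its Poisson integral, whence
\[
\pi R\,U(-iR)\le\int_\R\frac{R^2}{\alpha^2+R^2}\,U\da .
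\]
The left-hand side is $O(R|W(-iR)|^2)=O(R^{-2})$, and we let $R\to\infty$.

(ii) By (i) and \eqref{sup} we have $\|Z\|_\infty\le C(1+\|y\|_2^{1/2})$ and $\TT\le C(1+\|y\|_2)$ on the set. By \eqref{area forms},
\begin{equation}\label{V lower}
\VV\ge\tfrac12\|y\|_2^2-2\|Z\|_\infty\TT .
\end{equation}
Thus $\JJ\ge\frac12\|y\|_2^2-C(1+\|y\|_2^{3/2})$, which bounds $\|y\|_2$.

(iii) Write $\delta=\|Z\|_\infty$. We have $2\TT=-\int\xi y_\alpha\da$ and $y_\alpha^2=j(W)(j(W)+2+2\xi_\alpha)$. The Cauchy--Schwarz inequality yields $4\TT^2\le\SS(\delta^2\SS+2\|y\|_2^2)$, and therefore $2\TT\le(1+\frac14\delta^2)(\SS+\frac12\|y\|_2^2)$. Together with \eqref{V lower} this gives
\[
\JJ\ge\big(1-(a+\delta)(1+\tfrac14\delta^2)\big)\big(\SS+\tfrac12\|y\|_2^2\big).
\]
Since $a<1$, the claim follows from (i) and \eqref{sup}.
\end{proof}

The next two lemmas describe the behaviour of the functionals under weak convergence.

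\begin{lemma}\label{splitting}
Suppose that $\{F_n\}$ is bounded in $\XX$, that $F_n\to0$ locally uniformly on $\R$ and that $F_n'\to0$ in $L^1_{\rm loc}(\R)$. Then $\JJ(Y+F_n)-\JJ(Y)-\JJ(F_n)\to0$, uniformly for $Y$ in compact subsets of $\XX$. The same is true for $\SS$.
\end{lemma}

\begin{proof}
The functionals are integrals of local densities, and their Lipschitz estimates remain valid for integrals over subsets of $\R$. On $[-R,R]$ the contribution of $F_n$ tends to zero. Outside this interval the contribution of $Y$ is small for large $R$, uniformly in $n$. Uniformity in $Y$ follows from the Lipschitz bound.
\end{proof}

\begin{lemma}\label{defect}
\begin{itemize}
\item[(i)] Each bounded sequence in $\XX$ has a subsequence $\{Z_n\}$ which converges, weakly in $\Ha^2$ and in $L^1_{\rm loc}(\R)$, to some $Z\in\XX$, and for which
\[
|z_n'|\da\rightharpoonup|z'|\da+\nu
\]
with a measure $\nu\ge0$ satisfying $\nu(\R)\le\limsup\SS(Z_n)-\SS(Z)$.
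\item[(ii)] If $\nu$ is supported in $\{\alpha_1,\dots,\alpha_J\}$, where $J\geq0$, then $W_n\to W$ in $L^1_{\rm loc}(\R\setminus\{\alpha_1,\dots,\alpha_J\})$.
\item[(iii)] If $Z_n,Z\in\XX$, $Z_n\to Z$ in $L^2$ and $\limsup\SS(Z_n)\le\SS(Z)$, then $Z_n\to Z$ in $\XX$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The sequence is bounded in $BV_{\rm loc}(\R)$, and its limit is locally absolutely continuous by the theorem of F.~and M.~Riesz. Lower semicontinuity gives $\|W\|_*<\infty$ and $\nu\ge0$. Since $W_n\to W$ as distributions, $j(W_n)\da\rightharpoonup j(W)\da+\nu$, which bounds $\nu(\R)$.

(ii) Let $\varphi=(w-i)^{-J-2}\prod_j(w-\alpha_j)$. Then $\|\varphi z_n'\|_1\to\|\varphi z'\|_1$, and Newman's theorem applies.

(iii) The sequence is bounded by Lemma \ref{coercive}(i), and $\nu=0$ along every subsequence as in (i). By (ii), Lemma \ref{splitting} applies to $F_n=Z_n-Z$. It shows that $\SS(F_n)\to0$, and we conclude using Lemma \ref{coercive}(i).
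\end{proof}

\subsection{Regularity of critical points}

Let $C^s$ denote the H\"older--Zygmund spaces of bounded functions on $\R$. We need the Hankel estimate
\begin{equation}\label{Hankel}
\|\bar P(Af)\|_{C^{s-1/p}}\le C\|A\|_{C^s}\|f\|_p,\qquad f\in\Ha^p,\quad 1<p<\infty,\quad s>1/p .
\end{equation}
It holds because the part of $\bar P(Af)$ at frequencies of size $2^j$ involves only frequencies of $A$ of size at least $2^{j-2}$. The $L^p$-norm of this part is therefore $O(2^{-js})$, and Bernstein's inequality applies.

\begin{them}\label{regularity}
Every $Z\in\XX\setminus\{0\}$ with $\JJ'(Z)=0$ is a solitary wave with speed $\sqrt{2a}$.
\end{them}

\begin{proof}
Using both $Y$ and $iY$ in \eqref{derivative}, we find that the distribution $R:=\bar t_\alpha+ib$ has no positive frequencies. Choose a Schwartz function $\phi$ with $\hat\phi=1$ near $0$ and define
\[
A=\phi*(\bar t-1)-i\partial_\alpha^{-1}(b-\phi*b),\qquad q=\bar t-A .
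\]
The operator $\partial_\alpha^{-1}(I-\phi\,*)$ is convolution with a bounded, rapidly decaying function. Hence $A$ is continuous, square integrable and vanishes at infinity. Furthermore
\begin{equation}\label{A and q}
A'=\phi*R-ib,\qquad R=q'+\phi*R .
\end{equation}
It follows that $q\in\Ha^\infty$, and that $\phi*R$ lies in $\Ha^\infty$ together with all its derivatives.

\emph{Smoothness.} Factorise $z'=F_1F_2$, where $F_2$ is outer and $|F_1|=|F_2|=|z'|^{1/2}$ on $\R$. Then
\begin{equation}\label{F equation}
\overline F_2=\bar tF_1=qF_1+AF_1,\qquad \overline F_1=qF_2+AF_2\qquad\text{on }\R .
\end{equation}
Fix $\alpha_0\in\R$ and put $\psi=(w-\alpha_0-i)^{-1}$ and $f_j=\psi F_j\in\Ha^2$. The norms $\|f_j\|_2$ and the numbers $c_j=\overline{F_j(\alpha_0-i)}$ are bounded uniformly in $\alpha_0$. Multiplying \eqref{F equation} by $\psi$ and applying $\bar P$, we obtain
\begin{equation}\label{Hankel system}
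\psi\overline F_2=c_2\psi+\bar P(Af_1),\qquad \psi\overline F_1=c_1\psi+\bar P(Af_2).
\end{equation}
The left-hand sides equal $(\psi/\bar\psi)\bar f_2$ and $(\psi/\bar\psi)\bar f_1$, and $|\psi/\bar\psi|=1$.

Given $p\in(2,\infty)$, write $A=A_0+A_1$, where $A_0\in C_c^\infty$ and $\|A_1\|_\infty$ is so small that $f\mapsto\bar P(A_1f)$ has norm at most $\frac12$ on $L^2$ and on $L^p$. By \eqref{Hankel}, $\bar P(A_0f_j)\in L^2\cap L^\infty$. Solving \eqref{Hankel system} by a Neumann series shows that $f_j\in L^p$, with a bound independent of $\alpha_0$.

Thus $W$ is uniformly locally in $L^p$ for every $p<\infty$, and $A\in C^{1/2}$ by \eqref{A and q}. Whenever $A\in C^s$, equations \eqref{Hankel} and \eqref{Hankel system} give $F_1,F_2\in C^{s'}$ for all $s'<s$. Then $b\in C^{s'}$ and $A\in C^{s'+1}$. By iteration $A$, $F_1$, $F_2$ and $W$ are smooth with bounded derivatives. Being bounded, $W$ lies in $\Ha^2$, and therefore $W$ and $W'$ vanish at infinity.

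\emph{The Bernoulli condition.} By \eqref{F equation} the functions $qF_j\in\Ha^\infty$ are also smooth on $\R$ with bounded derivatives. Hence
\[
H:=z'(q'+\phi*R-ia)=F_2(qF_1)'-F_1'\,qF_2+z'(\phi*R-ia)
\]
belongs to $\Ha^\infty$ and is continuous on $\overline\HH$. It vanishes at every zero of $z'$ in $\HH$, and also at every zero of $z'$ on $\R$, since $F_2=0$ there. At all other points of $\R$,
\[
H=z'\big(\bar t_\alpha+i(y-a)\bar z'\big)=-i\big(\theta_\alpha|z'|+(a-y)|z'|^2\big).
\]
Thus $H$ is purely imaginary on $\R$ and hence constant. Letting $|\alpha|\to\infty$ shows that $H=-ia$. Consequently $z'$ has no zeros in $\overline\HH$, and \eqref{Bernoulli} holds.
\end{proof}

\section{Existence}

We now state our main theorem and derive it from two further results, whose proofs occupy the rest of the section.

\begin{them}\label{main}
For almost every $c\in(0,c_{\min})$ there exists a solitary wave with speed $c$.
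\end{them}

A key ingredient is the following `test path', which is constructed in the appendix. We write $d(Z)=-\inf_\R y\ge0$ for the depth of the lowest trough of $Z$.

\begin{them}\label{test path}
Let $Z\in\XX$, $K\in\mathfrak K$ and $N>0$. There is a continuous path $\Gamma\colon[0,1]\to\XX$ with $\Gamma(0)=Z$, $\JJ(\Gamma(1))<-N$ and
\[
\max_{[0,1]}\JJ\circ\Gamma<\JJ(Z)+\max_{r\ge0}\Phi_{K,d(Z)}(r).
\]
\end{them}

It is essential that the last inequality is strict. Define
\[
m=m(a)=\inf\Big\{\max_{[0,1]}\JJ\circ\Gamma\colon\Gamma\in C([0,1],\XX),\ \Gamma(0)=0,\ \JJ(\Gamma(1))<0\Big\}.
\]
Lemma \ref{coercive}(iii) and Theorem \ref{test path} show that $0<m<\infty$. Let $\CC$ be the component of the open set $\{\JJ<m\}$ which contains $0$. It is path connected and invariant under translations in $\alpha$, and by the definition of $m$
\begin{equation}\label{valley}
\JJ\ge0\ \text{ on }\CC,\qquad \JJ=m\ \text{ on }\partial\CC .
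\end{equation}

\begin{them}\label{PS}
Suppose that $m(\cdot)$ is differentiable at $a$. There are bounded sequences $\{Z_n\}\subset\XX$ and $\{Z_n^*\}\subset\CC$ such that
\[
\JJ(Z_n)\to m,\qquad\|\JJ'(Z_n)\|\to0,\qquad\|Z_n-Z_n^*\|\to0 .
\]
\end{them}

\begin{them}\label{compact}
Let $\{Z_n\}$ and $\{Z_n^*\}$ be as in Theorem \ref{PS}. After translations, a subsequence of $\{Z_n\}$ converges locally uniformly to a non-zero critical point of $\JJ$.
\end{them}

Since $\TT\ge0$, the function $m(\cdot)$ is non-increasing and therefore differentiable almost everywhere. Theorem \ref{main} thus follows from Theorems \ref{PS}, \ref{compact} and \ref{regularity}.

\begin{proof}[Proof of Theorem \ref{PS}]
Under the scaling $Z\mapsto\kappa Z(\cdot/\kappa)$ the functionals $\SS$, $\TT$ and $\VV$ are multiplied by $\kappa$, $\kappa^2$ and $\kappa^3$. The mountain-pass level of $\JJ+\varepsilon\SS$ is therefore $(1+\varepsilon)^{3/2}m(a/\sqrt{1+\varepsilon})=m+O(\varepsilon)$. Hence there is $R>1$ such that, for each small $\varepsilon>0$, some path $\Gamma_\varepsilon$ from $0$ to $\{\JJ<0\}$ satisfies $\JJ+\varepsilon\SS\le m+(R-1)\varepsilon$. At the points of $\Gamma_\varepsilon$ where $\JJ\ge m$ we have $\SS\le R-1$. By Lemma \ref{coercive}(ii) these points lie in a fixed bounded set.

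The set $\KK=\partial\CC\cap\{\SS\le R\}$ is bounded and non-empty. If the theorem were false, then for all small $\delta>0$ we would have $\|\JJ'(Z)\|>\delta$ whenever $\dist(Z,\KK)<2\delta$. By \eqref{weak continuity} and a partition of unity, there is then a locally Lipschitz vector field $v$ with $\|v\|\le1$ and $v(0)=0$ such that $\JJ'[v]\le0$ everywhere and $\JJ'[v]\le-\delta$ within distance $\delta$ of $\KK$.

Choose $\varepsilon$ with $R\varepsilon<\delta^2$, and let $\Gamma_\varepsilon$ flow along $v$ for time $\delta$. The new path still joins $0$ to $\{\JJ<0\}$, so by \eqref{valley} it contains a point $Z^{(1)}\in\partial\CC$. This point comes from a point $Z^{(0)}$ of $\Gamma_\varepsilon$ with $\JJ(Z^{(0)})\ge m$ and $\|Z^{(1)}-Z^{(0)}\|\le\delta$. For small $\delta$ it follows that $\SS(Z^{(1)})\le R$, that is, $Z^{(1)}\in\KK$. The whole trajectory therefore lies within distance $\delta$ of $\KK$, and we reach the contradiction $m=\JJ(Z^{(1)})\le m+R\varepsilon-\delta^2<m$.
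\end{proof}

We turn to Theorem \ref{compact}, passing to subsequences without further comment. The first step is to show that the sequence does not vanish.

\begin{props}\label{nonvanishing}
We have $\liminf\|Z_n\|_\infty>0$.
\end{props}

\begin{proof}
Suppose that $\|Z_n\|_\infty\to0$, and fix $\eta,s\in(0,1)$. Then $\|(Z_n^s)'\|_\infty\to0$, while $\|(Z_n^s)'\|_2$ is bounded. Since $j(W)=\frac12(\im W)^2+O(|W|^3)$, it follows that
\[
\SS((1-\eta)Z_n^s)=(1-\eta)^2\SS(Z_n^s)+o(1)\le(1-\eta)^2\SS(Z_n)+o(1).
\]
By \eqref{area forms} we have $\NN'(Z_n)[Z_n]=2\NN(Z_n)+o(1)$. Furthermore $\|Z_n-Z_n^s\|_2^2\le Cs\,\TT(Z_n)$, so that $|\NN'(Z_n)[Z_n-Z_n^s]|\le Cs^{1/2}+o(1)$. Using the convexity of $\SS$ and $\JJ'(Z_n)\to0$, we conclude that
\[
(2\eta-\eta^2)\SS(Z_n)\le\SS'(Z_n)[Z_n-(1-\eta)Z_n^s]+o(1)\le-2\eta\NN(Z_n)+Cs^{1/2}+o(1).
\]
Hence $2\eta m\le C\eta^2+Cs^{1/2}$. Letting $s\to0$ and then $\eta\to0$ contradicts $m>0$.
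\end{proof}

We translate $Z_n$ and $Z_n^*$ by the same amount so that $\liminf|Z_n(0)|>0$, and let $Z$ and $\nu$ be given by Lemma \ref{defect}(i).

\begin{props}\label{atoms}
The measure $\nu$ is a finite sum $\sum_j\ell_j\delta_{\alpha_j}$ of point masses.
\end{props}

\begin{proof}
Put $U_n=Z_n-Z$ and $\mu=|z'|\da+\nu$. Let $\chi\ge0$ be smooth and supported in a compact interval $I$. The commutator $[P,\chi]$ is compact from $L^2(\R)$ to the Sobolev space $H^1(\R)$, because its kernel in Fourier variables is a multiple of $\hat\chi(k-l)$ supported in $\{kl<0\}$. Hence $P(\chi U_n)-\chi U_n\to0$ in $H^1(\R)$. Since $\JJ'(Z_n)[P(\chi U_n)]\to0$, the right-hand side of \eqref{derivative}, evaluated at $Z_n$ with $Y=\chi U_n$, tends to zero.

Now $U_n\to0$ in $L^1_{\rm loc}$ and $\re(\bar t_nU_n')\ge|z_n'|-|z'|$. It follows that
\[
\int\chi\,d\nu\le C\limsup\int\chi|U_n||z_n'|\da\le C\mu(I)\int\chi\,d\mu ,
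\]
where we have used $\sup_I|U_n|\le\int_I(|z_n'|+|z'|)\da+o(1)$. Applying this inequality to finer and finer partitions of unity gives $\nu\le C\sum_\alpha\nu(\{\alpha\})^2\delta_\alpha$. Thus $\nu$ is purely atomic and each atom has mass at least $1/C$. Since $\nu(\R)<\infty$, there are finitely many.
\end{proof}

If $\nu=0$, then $W_n\to W$ in $L^1_{\rm loc}$ by Lemma \ref{defect}(ii). In that case $Z_n\to Z$ locally uniformly, $Z(0)\ne0$, and $\JJ'(Z)=0$ by \eqref{weak continuity}, so that Theorem \ref{compact} holds. We therefore assume that $\ell:=\sum_j\ell_j>0$ and seek a contradiction.

To separate the droplets from the rest of $Z_n$ we use the multipliers
\[
\varphi_\rho=\sum_j\varphi_{\rho,j},\qquad\varphi_{\rho,j}(w)=\frac{\rho^2}{(\rho+i(w-\alpha_j))^2}.
\]
For fixed $\rho>0$ and each compact interval $I$, Lemma \ref{defect} gives
\begin{align*}
\lim\|z_n'\varphi_\rho\|_1&=\|z'\varphi_\rho\|_1+\sum_j\ell_j|\varphi_\rho(\alpha_j)|,\\
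\limsup\int_I|z_n'(1-\varphi_\rho)-z'|\da&\le\|z'\varphi_\rho\|_1+\sum_j\ell_j|1-\varphi_\rho(\alpha_j)| .
\end{align*}
The right-hand sides tend to $\ell$ and $0$ as $\rho\to0$. We can thus choose $\rho_n\to0$ so slowly that, with $\varphi_n=\varphi_{\rho_n}$,
\begin{equation}\label{choice}
\|z_n'\varphi_n\|_1\to\ell,\qquad z_n'(1-\varphi_n)\to z'\quad\text{in }L^1_{\rm loc}(\R).
\end{equation}
Define
\[
Y_{n,j}(\alpha)=\int_{-\infty}^\alpha z_n'\varphi_{\rho_n,j},\qquad Y_n=\sum_jY_{n,j},\qquad F_n=Z_n-Y_n-Z .
\]
The derivative $Y_{n,j}'$ belongs to $\Ha^1$, so its integral is zero, and it tends to zero in $L^1$ outside any neighbourhood of $\alpha_j$. Moreover $Y_{n,j}$ is uniformly bounded, and $|Y_{n,j}(\alpha)|\le C\rho_n^2/|\alpha-\alpha_j|$ for $|\alpha-\alpha_j|\ge1$. Hence $\{Y_n\}$ is bounded in $\XX$ and tends to zero in $L^2$. By \eqref{choice}, $\{F_n\}$ satisfies the hypotheses of Lemma \ref{splitting}.

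Let $Y_n^*$ be defined in the same way from $Z_n^*$, with the same $\rho_n$, so that $\|Y_n^*-Y_n\|\to0$. Finally, set
\[
A_j=\lim\iint_\HH|Y_{n,j}'|^2,\qquad A=\sum_jA_j,\qquad B=\sum_j(a-y(\alpha_j))A_j,\qquad M=\lim\iint_\HH Y_n|Y_n'|^2 .
\]
The boundary form of \eqref{area forms} shows that $A=\lim\iint_\HH|Y_n'|^2$. Multiplying $Y_n$ by a complex number scales and rotates the droplets, and the next lemma records the effect on the action.

\begin{lemma}\label{expansion}
Let
\[
\Phi(\zeta)=|\zeta|\ell-|\zeta|^2B+|\zeta|^2\im(\zeta M),\qquad\zeta\in\C .
\]
The functions $\JJ(Z_n+(\zeta-1)Y_n)$ and $\JJ(Z_n^*+(\zeta-1)Y_n^*)$ both converge to $m+\Phi(\zeta)-\Phi(1)$, locally uniformly on $\C$ and in $C^2$ on $\{|\zeta-1|\le\frac14\}$. Moreover $M=-iG$ for a real number $G$, and
\begin{equation}\label{critical}
\ell=2B+3G .
\end{equation}
\end{lemma}

\begin{proof}
The functions $Z+F_n$ converge locally uniformly to $Z$, and their derivatives are locally uniformly integrable. The functions $Y_{n,j}'$ have integral zero and concentrate at $\alpha_j$. Expanding the densities of $\SS$ and $\NN$, we therefore find that $\JJ(Z+F_n+\zeta Y_n)-\JJ(Z+F_n)$ equals
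\[
|\zeta|\,\|Y_n'\|_1+\sum_j(y(\alpha_j)-a)\int_\R\im(\zeta Y_{n,j})\re(\zeta Y_{n,j}')\da+\frac12\int_\R\big(\im(\zeta Y_n)\big)^2\re(\zeta Y_n')\da+o(1).
\]
By \eqref{area forms} this tends to $\Phi(\zeta)$. The locally uniform convergence now follows from $\JJ(Z_n)\to m$ and the Lipschitz continuity of $\JJ$ on bounded sets.

Next observe that
\[
\SS(Z_n+\tau Y_n)=\SS(Z_n)+\int_\R|z_n'|\big(|1+\tau\varphi_n|-1\big)\da ,
\]
and that $|\varphi_n|\le2$ for large $n$. For $|\tau|\le\frac14$ all derivatives of this expression with respect to $\re\tau$ and $\im\tau$ are bounded uniformly in $n$. The same holds for the polynomial $\NN(Z_n+\tau Y_n)$ and for the starred functions, so the convergence takes place in $C^2$. Since $\JJ'(Z_n)\to0$, we obtain $\nabla\Phi(1)=0$, which means that $\re M=0$ and that \eqref{critical} holds.
\end{proof}

The fact that $Z_n^*$ lies in $\CC$ now allows us to remove the droplets.

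\begin{props}\label{deflate}
We have $\Phi(1)=\max_{r\ge0}\Phi(r)$, and $Z+F_n\in\CC$ for large $n$.
\end{props}

\begin{proof}
By Lemma \ref{expansion}, $\Phi(re^{i\vartheta})=r\ell-r^2B-r^3G\cos\vartheta$.

If $G\ge0$, then $\Phi'(r)$ is concave in $r$, equals $\ell>0$ at $r=0$ and vanishes at $r=1$. Hence $\Phi$ is strictly increasing on $[0,1]$, decreases strictly to $-\infty$ on $[1,\infty)$, and $\Phi''(1)<0$. In this case put $\zeta(\tau)=1+\tau$.

If $G<0$, then $\Phi(e^{i\vartheta})$ has a non-degenerate maximum at $\vartheta=0$ and is strictly decreasing in $|\vartheta|\le\pi$. The function $\frac{d}{dr}\Phi(-r)$ is concave, positive at $r=0$ and equal to $6G<0$ at $r=1$, so that $\Phi(-r)$ decreases to $-\infty$ for $r\ge1$. In this case put $\zeta(\tau)=e^{i\tau}$.

In both cases the $C^2$-convergence shows that $\tau\mapsto\JJ(Z_n^*+(\zeta(\tau)-1)Y_n^*)$ is concave on a fixed interval $[-\tau_0,\tau_0]$ for large $n$. On one of the two halves of this interval it therefore does not exceed its value at $\tau=0$, which is less than $m$. We may assume that this is the same half for all $n$, and we let $\zeta_0=\zeta(\pm\tau_0)$ correspond to its endpoint. Then $Z_n^*+(\zeta_0-1)Y_n^*\in\CC$ and $\Phi(\zeta_0)<\Phi(1)$.

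The action is now below $m$ by a fixed amount, so errors of size $o(1)$ are harmless. We may thus drop the stars and follow any path from $\zeta_0$ on which $\Phi<\Phi(1)$. If $\zeta_1$ is the endpoint of such a path, then $Z_n+(\zeta_1-1)Y_n\in\CC$ for large $n$.

If $G<0$, or if $G\ge0$ and $\zeta_0>1$, we can choose $\zeta_1$ with $\Phi(\zeta_1)$ arbitrarily negative, which contradicts \eqref{valley}. Hence $G\ge0$ and $\zeta_0<1$. Taking $\zeta_1=0$ completes the proof.
\end{proof}

It remains to compare the droplets with a single convex one.

\begin{lemma}\label{Steiner}
There is $K\in\mathfrak K$ with $|\partial K|\le\ell$, $|K|\ge A$ and $\int_K|\im\zeta|\,dA\ge G$.
\end{lemma}

\begin{proof}
Let $h$ be non-constant and holomorphic near the closed unit disc, and let $L$ be the length of its boundary curve. Let $n(\zeta)$ count the preimages of $\zeta$ in the disc, let $[u_0,u_1]$ be the range of $\im h$, and put $f(u)=\int_\R n(x+iu)\,dx$. The function $f$ is continuous and vanishes at $u_0$ and $u_1$. For all but finitely many $u\in(u_0,u_1)$ the boundary curve crosses the line $\im\zeta=u$ transversally, at two or more abscissae $x_i(u)$, and $f=\sum_i\pm x_i$. Therefore
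\[
L=\int_{u_0}^{u_1}\sum_i\sqrt{1+x_i'^2}\,du\ge\int_{u_0}^{u_1}\sqrt{4+f'^2}\,du .
\]
The last integral is the length of the curve bounding the Steiner symmetrisation $\{x+iu\colon|x|\le\frac12f(u),\ u_0\le u\le u_1\}$. Take the convex hull of this set and translate it by $-iu_1$. The result is an element of $\mathfrak K$ with perimeter at most $L$, area at least $\iint|h'|^2$, and moment $\int|\im\zeta|\,dA$ at least $\iint(u_1-\im h)|h'|^2$.

We apply this to dilates of $Y_n$, transferred to the disc. Their boundary curves have length at most $\|Y_n'\|_1$, and $\max\im Y_n\ge0$ because $Y_n$ vanishes at infinity. Blaschke's selection theorem yields a limiting convex set $K$ which satisfies the three inequalities. Its interior is non-empty, since $|B|+|G|\le CA$ and \eqref{critical} imply that $A>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Since $B\le(a+d(Z))A$, Lemma \ref{Steiner} gives $\Phi_{K,d(Z)}(r)\le\Phi(r)$ for all $r\ge0$. By Proposition \ref{deflate}, $\max_r\Phi_{K,d(Z)}(r)\le\Phi(1)$. Let $\Gamma$ be the path from Theorem \ref{test path}, with $N$ large. Lemmas \ref{splitting} and \ref{expansion} show that
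\[
\JJ(\Gamma(\tau)+F_n)\to\JJ(\Gamma(\tau))-\JJ(Z)+m-\Phi(1)
\]
uniformly in $\tau\in[0,1]$. The limit is less than $m$ for every $\tau$, and it is negative for $\tau=1$. For large $n$ the path $\Gamma+F_n$ thus starts at $Z+F_n\in\CC$, remains in $\CC$ and ends at a point where $\JJ<0$. This contradicts \eqref{valley}. Hence $\nu=0$, and the theorem follows.
\end{proof}

\appendix
\section{Test path}

In this appendix we prove Theorem \ref{test path}. We use three classical results on conformal maps (see Pommerenke \cite{Po}): the area theorem; Carath\'eodory's theorem that a Riemann map onto a Jordan domain extends to a homeomorphism of the closures; and Rad\'o's theorem that normalised Riemann maps converge uniformly on the closed disc when the bounding Jordan curves converge uniformly.

We first compute the change in the action when the fluid is modified near one boundary point.

\begin{lemma}\label{modification}
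Let $Z\in\XX$ and let $D$ be the closed disc of radius $\delta$ about $\alpha_0\in\R$. Let $\tilde z=w+\tilde Z$ be holomorphic in $\HH$ and continuous on $\overline\HH$. Suppose that $\tilde z\circ\chi=z$ for a univalent map $\chi\colon\HH\setminus D\to\HH$ which is real on $\R\setminus D$ and satisfies $\chi(w)=w+o(1)$ at infinity. Suppose also that the boundary curve of $\tilde z$ is that of $z$, with the arc $\Lambda=z(\R\cap D)$ replaced by a rectifiable arc $\tilde\Lambda$. Then $\tilde Z\in\XX$,
\[
\chi(w)=w+\frac{\gamma}{w-\alpha_0}+O(w^{-2}),\qquad\gamma\in\R,\quad|\gamma|\le\delta^2,
\]
and, with $|\cdot|$ denoting length, $\SS(\tilde Z)-\SS(Z)=|\tilde\Lambda|-|\Lambda|$ and
\begin{equation}\label{change}
\JJ(\tilde Z)-\JJ(Z)=|\tilde\Lambda|-|\Lambda|+\oint_{\tilde\Lambda-\Lambda}\big(\tfrac12y^2-ay\big)\,dx-\pi a\gamma .
\end{equation}
If $\delta\to0$ while $\tilde\Lambda$ remains bounded and $Z$ remains in a compact set, then $\|\tilde Z-Z\|_2\to0$.
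\end{lemma}

\begin{proof}
By reflection $\chi$ extends univalently to $\C\setminus D$. The area theorem gives $|\gamma|\le\delta^2$, and also $|\chi(w)-w|\le2\delta^2/|w-\alpha_0|$ and $|\chi'(w)-1|\le\frac34$ for $|w-\alpha_0|\ge2\delta$. The identity $\tilde Z\circ\chi=Z+w-\chi$ and the theorem of F.~and M.~Riesz now show that $\tilde Z\in\XX$. They also yield the last assertion.

The functionals $\SS=\int(ds-dx)$ and $\VV=\frac12\int y^2\,dx$ depend only on the boundary curve, whereas $2\TT$ is the limit of $\int y\,dx-\int y\da$ over large intervals. Let $S_R$ be the lower semicircle from $\alpha_0-R$ to $\alpha_0+R$. By Cauchy's theorem the change in $\int y\da$, taken over corresponding intervals, is the imaginary part of
\[
\int_{\chi(S_R)}\tilde Z\,dw-\int_{S_R}Z\,dw=\int_{S_R}\big\{Z(\chi'-1)+(w-\chi)\chi'\big\}\,dw .
\]
This tends to $-i\pi\gamma$ as $R\to\infty$, and \eqref{change} follows.
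\end{proof}

\begin{proof}[Proof of Theorem \ref{test path}]
Write $d=d(Z)$ and $\Phi_K=\Phi_{K,d}$, and fix $r_2>1$ with $\JJ(Z)+\Phi_K(r_2)<-N$. Note that $\max\Phi_K>0$. Suppose first that $y(\alpha_0)=-d$ for some $\alpha_0\in\R$, and put $p=z(\alpha_0)$. With clockwise orientation, Green's formula gives
\begin{equation}\label{Green}
r|\partial K|+\oint_{\partial(p+rK)}\big(\tfrac12y^2-ay\big)\,dx=\Phi_K(r).
\end{equation}
The construction depends on whether there is fluid immediately below $p$.

\medskip
\emph{Case 1: there are points $w\in\HH$ arbitrarily close to $\alpha_0$ with $\im z(w)<-d$.}

The curve $z(\R)$ does not meet $\Pi=\{\im\zeta<-d\}$, and $z=w+o(1)$ at infinity. By the argument principle each point of $\Pi$ has exactly one preimage in $\HH$, and we obtain a univalent map $h\colon\Pi\to\HH$ with $z\circ h=\mathrm{id}$. The cluster set of $h$ at a point $\zeta\in\partial\Pi$ is connected and contained in $z^{-1}(\zeta)$. This set is discrete in $\HH$ and contains no real interval, so the cluster set is a single point. Hence $h$ extends to a continuous injection $\overline\Pi\to\overline\HH$, and $h(p)=\alpha_0$ by the hypothesis of this case.

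For $r>0$ the set $E_r=h(p+rK)$ is a closed Jordan region in $\overline\HH$ with $\alpha_0$ on its boundary. Fix an interior point $k_0$ of $K$ and put $w_r=h(p+rk_0)$. We slit $\HH$ and $E_r$ along the arc $h([p,p+rk_0])$ and glue them crosswise.

Explicitly, define a two-sheeted covering $\pi_r$ of $\HH$ by the unit disc through
\[
\frac{\pi_r(\eta)-w_r}{\pi_r(\eta)-\bar w_r}=\eta^2 .
\]
The slit lifts to a crosscut which divides the disc into two halves. Let $\Sigma_r$ be the union of one half with the interior of $\pi_r^{-1}(E_r)$. This is a Jordan domain, bounded by a lift of $\R\cup\{\infty\}$ and a lift of $\partial E_r$. Let $\omega_r$ be the composition of $\pi_r$ with a Riemann map $\HH\to\Sigma_r$, normalised so that $\omega_r(w)=w+O(1/w)$ at infinity. Then $\omega_r$ maps $\HH$ into itself, and its boundary values trace $\R$ with the clockwise loop $\partial E_r$ inserted at $\alpha_0$.

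Define $Z_r=z\circ\omega_r-w$. Its boundary curve is that of $Z$ with the loop $\partial(p+rK)$ inserted at $p$. Lemma \ref{modification} applies with $D\supset E_r$ and with $\chi$ a branch of $\omega_r^{-1}$, so that $\omega_r(w)-w=-\gamma_r/w+O(w^{-2})$. The bounded harmonic function $-\im(\omega_r-w)$ is non-negative on $\R$ and does not vanish identically. By Poisson's formula its value at $-iR$ is at least a positive multiple of $1/R$ for large $R$, whence $\gamma_r>0$. Equations \eqref{change} and \eqref{Green} now give
\[
\JJ(Z_r)=\JJ(Z)+\Phi_K(r)-\pi a\gamma_r<\JJ(Z)+\Phi_K(r).
\]

The curve $\partial\Sigma_r$ depends continuously on $r>0$. By Rad\'o's theorem, and reflection near infinity, $\omega_r-w$ depends continuously on $r$ in the supremum norm and is $O(1/w)$ locally uniformly in $r$. Hence $r\mapsto Z_r$ is continuous in $L^2$. As $r\to0$ the set $E_r$ shrinks to $\alpha_0$, so that $Z_r\to Z$ in $L^2$ by Lemma \ref{modification}. Since $\SS(Z_r)=\SS(Z)+r|\partial K|$, Lemma \ref{defect}(iii) shows that $r\mapsto Z_r$, with $Z_0=Z$, is a continuous map $[0,r_2]\to\XX$. This is the required path.

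\medskip
\emph{Case 2: $\im z\ge-d$ on a half-disc in $\HH$ centred at $\alpha_0$.}

Here the inequality is strict inside the half-disc, by the minimum principle. The droplet does not overlap this part of the fluid, and we gain instead by cutting a corner. Let $\varepsilon>0$ be small. Below, $C$ and $c_0$ are positive constants which are independent of $\varepsilon$ and of $r\le r_2$.

\emph{A short crosscut.} Choose $s>0$ so small that $\|Z^s-Z\|\le\varepsilon^2$ and $|g(\alpha_0)|\le\varepsilon^2$, where
\[
g(w)=w+Z^s(w)-p .
\]
This function is holomorphic near $\overline\HH$, and $\im g>0$ on a fixed closed half-disc about $\alpha_0$. There $1/g$ takes its values in a half-plane, so its norm in the Hardy space of exponent $\frac34$ is bounded uniformly in $s$ (see \cite{Du}). By the Hardy--Littlewood maximal theorem, the set of real points near $\alpha_0$ at which the non-tangential maximal function of $1/g$ is at least $1/(3\varepsilon)$ has measure at most $C\varepsilon^{3/4}$. We can therefore find $\delta\le C\varepsilon^{3/4}$ such that neither of the points $\alpha_0\pm\delta$ belongs to this set. The lower semicircle joining these points lies in the union of the right-angled cones based at them, so that $|g|>3\varepsilon$ on it.

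After increasing $\varepsilon$ by a factor less than $2$, we may assume that it is a regular value of $|g|$ and of its restriction to $\R$. Since $g$ has no zeros inside the semicircle, the level set $\{|g|=\varepsilon\}$ consists there of finitely many analytic crosscuts of $\HH$, transversal to $\R$. Let $\mathfrak c$ be the outermost one which separates $\alpha_0$ from infinity, and let $\Omega$ be the unbounded component of $\HH\setminus\mathfrak c$. Then $|g|>\varepsilon$ in $\Omega$ near $\mathfrak c$. The argument of $g$ is strictly monotone along $\mathfrak c$, so $g$ maps $\mathfrak c$ bijectively onto an arc of the circle $|\zeta|=\varepsilon$, whose endpoints $e_\pm$ satisfy $0<\arg e_+<\arg e_-<\pi$.

Let $L$ be the length of the part of the surface cut off by $\mathfrak c$. Then $L\ge2\varepsilon-2\varepsilon^2$. Moreover $L\to0$ as $\varepsilon\to0$, because the functions $(Z^s)'$ are locally uniformly integrable.

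\emph{A new cap.} Fix two interior points of $K$ with the same modulus $\rho$, subtending an angle $\vartheta\in(0,\pi)$ at $0$. Put $r_1=\varepsilon/\rho$, and let $k_\pm$ be the corresponding points of $r_1K$, labelled so that $e_+,k_+,k_-,e_-$ occur in clockwise order on the circle $|\zeta|=\varepsilon$. One of the clockwise angles from $e_+$ to $k_+$ and from $k_-$ to $e_-$ is at most $\pi-\frac12\vartheta$. We assume that it is the first; the other case is symmetric.

For $r\in[r_1,r_2]$ let $H_r$ be the union of $rK$, the triangle with vertices $0,e_+,k_+$, and the sector with vertex $0$ and arc $g(\mathfrak c)$. Let $k_r$ be the first point of $rK$ on the segment from $e_+$ to $k_+$. Then $H_r$ is a Jordan region which increases with $r$. Its boundary consists of $g(\mathfrak c)$, the segment $[e_+,k_r]$, the clockwise arc of $\partial(rK)$ from $k_r$ to $0$, and the segment $[0,e_-]$.

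We have $\varepsilon\sin\frac14\vartheta\le|k_r|\le\varepsilon$, and the angle at $0$ between $e_+$ and $k_r$ is at most $\pi-\frac12\vartheta$. Hence $|e_+-k_r|\le\varepsilon+|k_r|-c_0\varepsilon$. The omitted arc of $\partial(rK)$ has length between $|k_r|$ and $C\varepsilon$, so that
\begin{equation}\label{corner}
|\partial H_r\setminus g(\mathfrak c)|\le r|\partial K|+2\varepsilon-c_0\varepsilon .
\end{equation}

Glue $\Omega$ to $H_r$ along $\mathfrak c$ by means of $g$. Near $\mathfrak c$ this map is conformal and places the two pieces on opposite sides of the circle $|\zeta|=\varepsilon$. We thus obtain a simply connected Riemann surface $\Sigma_r$, which carries a holomorphic function equal to $p+g$ on $\Omega$ and to $p+\zeta$ on $H_r$. Gluing slightly larger pieces for $r=r_2$ and uniformising, we see that the $\Sigma_r$ form a continuous family of Jordan domains in one planar domain.

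Let $w+Z_r$ be the composition of the above function with a Riemann map $\HH\to\Sigma_r$, normalised so that Lemma \ref{modification} applies to $Z^s$ and $Z_r$, with the radius $\delta$ chosen above. As in Case 1, Rad\'o's theorem and Lemma \ref{defect}(iii) show that $r\mapsto Z_r$ is a continuous map $[r_1,r_2]\to\XX$.

\emph{The action.} The difference between the boundary curves of $Z_r$ and $Z^s$ is the sum of the clockwise loop $\partial(p+rK)$ and a closed curve near $p$ of length at most $L+C\varepsilon$. The latter contributes at most $C(L+\varepsilon)^2$ to the integral in \eqref{change}. Using \eqref{Green}, \eqref{corner} and $|\gamma|\le\delta^2\le C\varepsilon^{3/2}$, we obtain
\[
\JJ(Z_r)\le\JJ(Z^s)+\Phi_K(r)-c_0\varepsilon+(2\varepsilon-L)+C(L+\varepsilon)^2+C\varepsilon^{3/2}.
\]
Since $L$ is small and $L\ge2\varepsilon-2\varepsilon^2$, the two terms involving $L$ add up to at most $C\varepsilon^2$. Also $\JJ(Z^s)\le\JJ(Z)+C\varepsilon^2$. For small $\varepsilon$ we conclude that
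\[
\JJ(Z_r)<\JJ(Z)+\Phi_K(r),\qquad r\in[r_1,r_2].
\]

Finally, $\SS(Z_{r_1})\le\SS(Z)+C\varepsilon$, and $Z_{r_1}\to Z$ in $L^2$ as $\varepsilon\to0$ by Lemma \ref{modification}. By Lemma \ref{defect}(iii) the convergence holds in $\XX$. For small $\varepsilon$ we therefore have $\JJ<\JJ(Z)+\max\Phi_K$ on the segment from $Z$ to $Z_{r_1}$. This segment, followed by $r\mapsto Z_r$, is the required path.

\medskip
\emph{Case 3: $y$ does not attain its infimum.}

Since $y$ vanishes at infinity, $d=0$. Case 1 applies to the rest state and provides a path $\Gamma_0$ starting at $0$, with $\max\JJ\circ\Gamma_0<\max\Phi_K$ and with $\JJ(\Gamma_0(1))$ as negative as we please. By Lemma \ref{splitting} and translation invariance,
\[
\JJ\big(Z+\Gamma_0(\tau)(\cdot-n)\big)\to\JJ(Z)+\JJ(\Gamma_0(\tau))
\]
uniformly in $\tau$ as $n\to\infty$. For large $n$ the path $\tau\mapsto Z+\Gamma_0(\tau)(\cdot-n)$ thus has the required properties.
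\end{proof}

\end{document}
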